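\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\Agf}{\mathsf A}\newcommand{\Bgf}{\mathsf B}
\newcommand{\Cgf}{\mathsf C}\newcommand{\Mgf}{\mathsf M}
\newcommand{\Pgf}{\mathsf P}\newcommand{\Qgf}{\mathsf Q}
\newcommand{\Rgf}{\mathsf R}\newcommand{\Sgf}{\mathsf S}
\newcommand{\Tgf}{\mathsf T}
\newcommand{\cH}{\mathcal H}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\bx}{\mathbf x}\newcommand{\bv}{\mathbf v}
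\newcommand{\qs}{\mathbb Q}\newcommand{\cs}{\mathbb C}
\newcommand{\zs}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vv}{v}\DeclareMathOperator{\ff}{f}
\DeclareMathOperator{\ee}{e}\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Tpol}{T}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Coloured quadrangulations and the Potts model]
{The generating function of coloured quadrangulations, and the Potts
model on planar maps with prescribed degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tutte proved that the generating function of properly $q$-coloured planar
triangulations satisfies a polynomial differential equation. For
quadrangulations, the case of three colours was solved by
Bousquet-M\'elou and Elvey Price, in the guise of Eulerian orientations of
4-valent maps.

We count $q$-coloured quadrangulations for every $q$. The answer is an
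explicit system of three differential equations of order one. It has a
symmetry exchanging $q$ and $3-q$, which accounts for the coincidence
observed by these authors between Eulerian orientations ($q=3$) and
internally inactive spanning trees ($q=0$). For $q\neq1$, the series is
algebraic exactly when $q=2$ or $q=(3\pm\sqrt5)/2$. For integers $q\ge4$,
its coefficients grow like $\mu^nn^{-5/2}$.

More generally, we prove that the $q$-state Potts model on planar maps with
arbitrary bounded vertex degrees has a differentially algebraic generating
function, at every temperature. The solution is governed by a reflection
group, and the series that also records the root degree is algebraic if and
only if this group is finite. This yields two new algebraic cases, attached
to the groups $H_3$ and $H_4$.
\end{abstract}

\keywords{planar maps, colourings, Potts model, reflection groups,
differentially algebraic series}
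\maketitle

%==================================================================
\section{Introduction}
%==================================================================

Between 1973 and 1984, Tutte devoted a long series of papers to the number
of planar triangulations properly coloured with $q$ colours. He found that
their generating function satisfies a non-linear differential
equation~\cite{tutte-revisited}. The question reappeared in physics in a
more general form, the \emph{Potts model} on a random lattice, where all
colourings are allowed and monochromatic edges receive a weight
$\nu$~\cite{kazakov,daul,eynard-bonnet,zinn-dilute,bbg}. Bernardi and
Bousquet-M\'elou solved this model for triangulations and for unrestricted
maps. In both cases the generating function is differentially
algebraic~\cite{BeBM-de}, and it is algebraic when $q=2+2\cos\vartheta$
with $\vartheta/\pi\in\qs\setminus\zs$~\cite{BeBM-alg}.

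Much less is known for other degrees, starting with quadrangulations and
their duals, the 4-valent (or \emph{quartic}) maps. The case $q=1$ is plain
map enumeration. The case $q=2$ is the Ising model, which is algebraic for
all bounded degrees~\cite{BMS}. One limit $q\to0$ counts spanning forests,
and is differentially algebraic~\cite{BMC}. Matrix integrals with
potentials of higher degree have also been considered in
physics~\cite{anw}. Finally, Bousquet-M\'elou and Elvey Price~\cite{BMEP}
counted Eulerian orientations of quartic maps, which are equivalent to
3-coloured quadrangulations. Their result has since been
refined~\cite{EPZJ,BMEP-refined} and given a bijective
counterpart~\cite{ads}, always through a height function that is specific
to three colours.

Two features of their solution were unexplained. The series is
transcendental, although 3-coloured triangulations have an algebraic
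generating function. Moreover, it involves the same auxiliary series as the
enumeration of quartic maps weighted by the value $\Tpol_M(0,1)$ of their
Tutte polynomial. In this paper we solve the Potts model for all $q$, all
$\nu$ and all bounded degrees, and this explains both features.

Our first theorem is the counterpart for quadrangulations of Tutte's
equation. All maps are planar and rooted.

\begin{Theorem}\label{thm:quad}
Write $p=3-q$, and $\Lambda F=3F-2tF'$ for a series $F(t)$. There is a
unique triple $(\Rgf,\Sgf,\Tgf)$ of formal power series in $t$ with
constant term $0$ such that $\Rgf'(0)=1$ and
\beq\label{system}
\Rgf'\Sgf'=1+3\Lambda(p\Sgf-q\Rgf),\qquad
\Rgf'\Tgf'=\Lambda(\Rgf+3p\Tgf),\qquad
\Sgf'\Tgf'=\Lambda(\Sgf-3q\Tgf).
\eeq
The generating function of properly $q$-coloured quadrangulations, counted
by faces, with prescribed colours on the root edge, is
\[
\Qgf(t)=\frac{2\,(t-\Rgf(t))}{3(q-1)\,t^2}-1 .
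\]
It has the following properties.
\begin{enumerate}
\item Replacing $q$ by $3-q$ transforms $\Rgf(t)$ into $-\Sgf(-t)$.
\item The series $\Qgf$ satisfies a polynomial differential equation of
order $3$.
\item For a complex number $q\ne1$, it is algebraic if and only if $q=2$
or $q=(3\pm\sqrt5)/2$.
\item For an integer $q\ge4$, there are positive constants $\kappa$ and
$\mu$ such that $[t^n]\Qgf\sim\kappa\,\mu^nn^{-5/2}$.
\end{enumerate}
\end{Theorem}

With $\bar q=q-1$, the expansion of $\Qgf$ begins with
\[
\Qgf(t)=2\bar q\,t+(9\bar q^2-\bar q+1)\,t^2
+(54\bar q^3-16\bar q^2+18\bar q-2)\,t^3+\cdots .
\]
For $q=2$ we find the numbers $2,9,54$ of quadrangulations, and for $q=3$
the numbers $4,35,402$ of quartic Eulerian orientations.

\medskip
\noindent{\bf Remark.} When $q=3$, the series $\Rgf$ is the one
of~\cite[Thm.~1.1]{BMEP}. By Property~(1), the series $\Sgf$ then describes
the case $q=0$. More precisely, $\Sgf=t-\frac32(t^2+F)$, where
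$F=\sum_M\Tpol_M(0,1)\,t^{\ff(M)}$, the sum runs over quartic maps and
$\ff(M)$ is the number of faces. The first equation of~\eqref{system} reads
\[
F'=\frac23\left(1-21t-\frac{1-27\Rgf}{\Rgf'}\right).
\]
Thus the coincidence noticed in~\cite{BMEP} is one instance of a
reciprocity between $q$ colours and $3-q$ colours.

\medskip
We now fix $m\ge3$ and allow all vertex degrees up to $m$. Let $Z_M(q,\nu)$
count the colourings of the vertices of $M$ in $q$ colours, with a weight
$\nu$ per monochromatic edge, the colour of the root vertex being
prescribed. Define
\[
\Mgf(t)=\sum_M Z_M(q,\nu)\,w^{\ff(M)}\prod_{v}\big(t\,g_{\deg v}\big),
\]
where the sum runs over maps whose vertices $v$ all have degree in
$\{1,\dots,m\}$.

\begin{Theorem}\label{thm:DA}
The series $\Mgf(t)$ satisfies a non-trivial differential equation in $t$,
of order at most $\binom m2+1$, with coefficients in
$\qs[q,\nu,w,g_1,\dots,g_m,t]$. It remains differentially algebraic,with the same bound on the order, under any specialisation of $q,\nu,w$
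and the $g_k$.
\end{Theorem}

The underlying differential system is given in Theorem~\ref{thm:system}. By
duality, face degrees can be prescribed instead of vertex degrees. In
particular, $q$-coloured $m$-angulations have a differentially algebraic
generating function for all $q$ and~$m$.

For our last result we leave the degree $\rd(M)$ of the root vertex
unrestricted, and set
\[
\Pgf(t,x)=\sum_M Z_M(q,\nu)\,w^{\ff(M)}x^{\rd(M)}
\prod_{v\text{ non-root}}\big(t\,g_{\deg v}\big),
\qquad\text{so that}\quad \Mgf=\sum_{k=1}^m tg_k\,[x^k]\Pgf .
\]

\begin{Theorem}\label{thm:alg}
Let $q\in\cs$. The series $\Pgf$ is algebraic over
$\cs(\nu,w,g_1,\dots,g_m,t,x)$ if and only if one of the following holds:
\begin{itemize}
\item $q=1$ or $q=2$;
\item $m=3$ and $q=2+2\cos\vartheta$ with
$\vartheta/\pi\in\qs\setminus\zs$;
\item $m\in\{4,5\}$ and $q=(3\pm\sqrt5)/2$.
\end{itemize}
In these cases $\Mgf$ and all its specialisations are algebraic.
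\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} Algebraicity in the first two cases is essentially
known~\cite{BMS,BeBM-alg}. To our knowledge, the third case and the
converse are new. So are Theorem~\ref{thm:quad} and, for $m\ge4$,
Theorem~\ref{thm:DA}, apart from the special cases recalled above.\\
{\bf 2.} For $q=4\cos^2(\pi/n)$, the condition says that
$\{n,3,\dots,3\}$ is the Schl\"afli symbol of a regular polytope of
dimension $m-1$. Three colours and $m=4$ give the symbol $\{6,3\}$ of the
hexagonal tiling, which is infinite. This is the source of the
transcendence found in~\cite{BMEP}.\\
{\bf 3.} Several of our tools come from elsewhere. The functional equations
are a combinatorial form of loop equations for Kazakov's matrix
model~\cite{kazakov}. The change of variable of Section~\ref{sec:sol} is
the one that solves the matrix model in an external field (see~\cite{bceg});
for cubic potentials, that model underlies~\cite{daul,zinn-dilute}. Borot
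and Eynard~\cite{borot-eynard} used reflection groups to decide the
algebraicity of other matrix models. The equations of
Theorem~\ref{thm:system} are isomonodromy equations of the kind that
Dubrovin attaches to Frobenius manifolds~\cite{dubrovin}, and our
transcendence proof adapts the braid argument of Dubrovin and
Mazzocco~\cite{DM}.

\medskip
\noindent{\bf Outline of the paper.} Section~\ref{sec:def} fixes the
notation. In Section~\ref{sec:func} we write functional equations for
coloured maps, and in Section~\ref{sec:sol} we construct their solution as
an analytic function. Section~\ref{sec:group} shows that the monodromy of
this function is a reflection group. From this we derive the
system~\eqref{system} in Section~\ref{sec:quad}, and
Theorem~\ref{thm:DA} in Section~\ref{sec:gen}. In
Section~\ref{sec:nature} we prove Theorem~\ref{thm:alg} and
Properties~(2)--(4) of Theorem~\ref{thm:quad}. Section~\ref{sec:final}
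lists some questions that we leave open.

%==================================================================
\section{Definitions}\label{sec:def}
%==================================================================

\subsection{Planar maps}
A \emph{map} is a connected multigraph drawn on the oriented sphere without
crossings, up to deformation. It is \emph{rooted} by the choice of a
corner, or equivalently of an oriented edge. We denote by $\vv(M)$,
$\ee(M)$ and $\ff(M)$ its numbers of vertices, edges and faces, and by
$M^*$ its dual. The map reduced to a vertex is allowed. A
\emph{quadrangulation} is a map whose faces all have degree~$4$. If it has
$n$ faces, then it has $2n$ edges and $n+2$ vertices.

\subsection{Colourings}
The sum $Z_M(q,\nu)$ is a polynomial in $q$ and $\nu$, equivalent to the
Tutte polynomial of $M$~\cite{welsh}. Hence $q$ may be any complex number,
or an indeterminate. The chromatic polynomial is $\chi_M(q)=qZ_M(q,0)$, and
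\[
\Qgf(t)=\sum_{Q\text{ quadrangulation}}
\frac{\chi_Q(q)}{q(q-1)}\,t^{\ff(Q)} .
\]
The duality between flows and colourings reads
$Z_M(q,1-q)=(-1)^{\ee(M)}q^{\vv(M)-2}\chi_{M^*}(q)$. Consider a map whose
root vertex has degree $2$ and whose $n$ other vertices have degree $4$.
Its dual is a single edge if $n=0$, and otherwise a quadrangulation with
$n$ faces whose root edge has been doubled. Consequently, if $\nu=1-q$,
$g_4=1/q$ and all other $g_k$ vanish,
\beq\label{PQ}
[x^2]\Pgf(t,x)=-(q-1)\,w^2\big(1+\Qgf(tw)\big).
\eeq

\subsection{Formal power series}\label{sec:fps}
We write $[x^k]F$ for the coefficient of $x^k$ in $F$, and $[x^{<0}]F$,
$[x^{\ge0}]F$ for its negative and non-negative parts. A series is
\emph{differentially algebraic} if it satisfies a non-trivial polynomial
differential equation.

We often use the following \emph{specialisation principle}. Assume that
some series or holomorphic functions satisfy a non-trivial polynomial
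relation involving a parameter $c$, and that they can be evaluated at
$c=c_0$. After dividing the relation by the largest possible power of
$c-c_0$, we can set $c=c_0$ and obtain a relation that is still
non-trivial. Several parameters are treated one at a time. In particular,
the coefficients in $x$ of an algebraic series are algebraic.

%==================================================================
\section{Functional equations for coloured maps}\label{sec:func}
%==================================================================

From now on $d=m-1$ and $b=\nu-1$. We set $t=1$ in $\Pgf$, since this
variable is recovered by replacing $g_k$ with $tg_k$.

\begin{Definition}
An \emph{$(i,j)$-map} is a map whose root vertex has degree $i+j$ and whose
other vertices have degree at most $m$. The half-edges at the root vertex
are numbered anticlockwise, starting from the root corner. The last $j$ of
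them, and the edges that contain them, are \emph{neutral}.
\end{Definition}

Let $H_{i,j}$ count coloured $(i,j)$-maps whose root vertex has colour $1$,
with a weight $w$ per face, $g_k$ per non-root vertex of degree $k$, and
$\nu$ per monochromatic edge that is not neutral. Thus
$H_{i,0}=[x^i]\Pgf$. By Euler's relation, each monomial in $w,g_1,g_2$
comes from finitely many maps, and hence occurs in finitely many of the
$H_{i,j}$.

\begin{Proposition}\label{prop:func}
We have $H_{0,0}=w$ and, for $i,j\ge0$,
\begin{align}
H_{i+1,j}&=H_{i,j+1}+b\sum_kg_kH_{i+k-1,j}
+b\sum_{i'+i''=i-1}H_{i',0}H_{i'',j},\label{eqA}\\
H_{0,j+1}&=q\sum_kg_kH_{k-1,j}+\sum_{j'+j''=j-1}H_{0,j'}H_{0,j''}.
\label{eqB}
\end{align}
\end{Proposition}
\begin{proof}
It suffices to treat positive integers $q$. The series $H_{i+1,j}$ and
$H_{i,j+1}$ count the same coloured maps. Let $e$ be the edge containing
the half-edge $i+1$. The two weights agree unless $e$ is monochromatic and
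is not neutral in the $(i+1,j)$-map. In that case their difference is
obtained by giving $e$ the weight $b$. If $e$ leads to another vertex, of
degree $k$, we contract it and obtain an arbitrary coloured
$(i+k-1,j)$-map. If $e$ is a loop, its other half is among the first $i$
half-edges. The loop then separates an $(i',0)$-map from an $(i'',j)$-map,
with $i'+i''=i-1$. This gives~\eqref{eqA}.

In a $(0,j+1)$-map, the colour of the root vertex plays no role. If the
first edge is a loop, we split the map as before. Otherwise it leads to a
vertex of some degree $k$, with one of $q$ colours. We contract the edge
and give this colour to the merged vertex. As colours play symmetric roles,
this gives~\eqref{eqB}.
\end{proof}

\begin{Lemma}\label{lem:unique}
Fix complex values of $q,b,g_3,\dots,g_m$, and let $\eps>0$ satisfy
\beq\label{eps}
(|b|+2|q|)\sum_{k\ge3}|g_k|(6\eps)^{k-2}<\tfrac12 .
\eeq
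Let $\tilde H_{i,j}\in\cs[[w,g_1,g_2]]$ be series with no constant term
that satisfy the equations of Proposition~\ref{prop:func}. Assume that the
coefficient of each fixed monomial in $\tilde H_{i,j}$ is
$O((3\eps)^{i+j})$. Then $\tilde H_{i,j}=H_{i,j}$.
\end{Lemma}
\begin{proof}
Otherwise, take a monomial of minimal total degree for which the
coefficients $c_{i,j}$ of $\tilde H_{i,j}-H_{i,j}$ are not all zero. Then
$c_{0,0}=0$ and
\[
c_{i+1,j}=c_{i,j+1}+b\sum_{k\ge3}g_kc_{i+k-1,j},\qquad
c_{0,j+1}=q\sum_{k\ge3}g_kc_{k-1,j}.
\]
The number $C=\sup|c_{i,j}|(6\eps)^{-i}(3\eps)^{-j}$ is finite and
positive. These relations and~\eqref{eps} give $C<C$, a contradiction.
\end{proof}

Let us rewrite the equations in terms of
\beq\label{defH}
\Phi(x)=x-b\sum_kg_kx^{k-1},\qquad
\cH(x,y)=b\sum_{i,j\ge0}\frac{H_{i,j}}{x^{i+1}y^{j+1}},
\eeq
and of $\cV(x)=[y^{-1}]\cH$ and $\cW(y)=[x^{-1}]\cH$. Note that
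$\cV(x)=\frac bx\Pgf(1,1/x)$. When $b\ne0$, the pair
\eqref{eqA}--\eqref{eqB} is equivalent to
\begin{gather}
[x^{<0}y^{<0}]\Big(\big(y-\Phi(x)+\cV(x)\big)\cH(x,y)\Big)=0,
\label{eqA2}\\
\cW(y)^2=[y^{<0}]\big((b+q)\,y\,\cW(y)\big)-q\,[x^{-2}]\cH(x,y).
\label{eqB2}
\end{gather}
Here we have used the case $i=0$ of~\eqref{eqA} to eliminate the $g_k$
from~\eqref{eqB}.

%==================================================================
\section{Solution of the functional equations}\label{sec:sol}
%==================================================================

In this section we build an analytic function and check that it solves the
above equations. We fix $q\in\cs$ and a non-zero number $b^\circ$. A
\emph{parameter} is a triple $(\Phi,\ell,\tau)$, where $\Phi$ is a
polynomial of degree $d$, $\ell(y)=\ell_1y+\ell_0$, and $\tau\in\cs$.
Parameters range over a small ball $\cU\subset\cs^{d+4}$ centred at
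\[
\Phi^\circ(x)=x+x^d,\qquad \ell^\circ(y)=(b^\circ+q)y,\qquad\tau^\circ=0 .
\]
A parameter is \emph{combinatorial} if $\ell_0=0$. It then determines
$b=\ell_1-q$, $w=\tau/b$, and the weights $g_k$ through~\eqref{defH}.

Choose $\eps>0$ so small that~\eqref{eps} holds near the centre of $\cU$,
and that all polynomials $P$ of degree $d$ close to $\Phi^\circ$ have the
following properties.
\begin{itemize}
\item For $|z|\le9\eps$, we have $|P(z)-z|<\eps/2$.
\item For $|y|\le8\eps$, the roots $z_1(y),\dots,z_d(y)$ of $P(z)=y$ are
holomorphic in $y$, with $|z_1(y)-y|<\eps/2$ and $|z_j(y)|>9\eps$ for
$j\ge2$.
\end{itemize}
Observe that all roots have modulus larger than $2\eps$ when
$|y|\ge3\eps$.

Let $\cB$ be the Banach space of series $\cW=\sum_{j\ge1}c_jy^{-j}$ with
norm $\sum|c_j|\eps^{-j}$. Given $P$ and $\cW\in\cB$, let $\Omega(z)$ be
the negative part of the Laurent expansion of $\cW(P(z))$ in the annulus
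$3\eps/2<|z|<9\eps$. Define
\[
X(z)=z+\Omega(z),\qquad x_j(y)=X(z_j(y)),
\]
\[
N(y)=z_1(y)-\sum_{j\ge2}\Omega(z_j(y)),\qquad U(y)=\ell(y)-qN(y).
\]
The functions $N$, $U$ and $x_2,\dots,x_d$ are holomorphic for
$|y|\le8\eps$. The sum $\sum_j\Omega(z_j(y))$ is holomorphic for
$|y|\ge3\eps$ and vanishes at infinity, and its difference with $\cW$
extends holomorphically to the disc $|y|\le8\eps$. By Liouville's theorem
this sum equals $\cW$. Hence
\beq\label{x1}
x_1(y)=\cW(y)+N(y)\qquad\text{for }3\eps\le|y|\le8\eps.
\eeq

\begin{Theorem}\label{thm:sol}
If $\eps$ and then $\cU$ are small enough, there is for each parameter a
unique pair $(P,\cW)$ close to $(\Phi^\circ,0)$ such that
\beq\label{fixed}
P(z)=[z^{\ge0}]\Phi(X(z)),\qquad
[y^{<0}]\big(\cW\,(U-\cW)\big)=0,\qquad [y^{-1}]\cW=\tau.
\eeq
It depends holomorphically on the parameter. Define $\cV(x)$, for
$|x|\ge3\eps$, by
\beq\label{defV}
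P(z)=\Phi(X(z))-\cV(X(z)).
\eeq
Then $\cV(x)=\tau/x+O(x^{-2})$. For combinatorial parameters, the Taylor
expansion of $\cV$ in $w,g_1,g_2$ is the series $\frac bx\Pgf(1,1/x)$.
\end{Theorem}
\begin{proof}
The equations~\eqref{fixed} are holomorphic in $(P,\cW)$ and in the
parameter, and $(\Phi,0)$ solves them when $\tau=0$. At the centre of $\cU$
we have $U(y)=yE(y)$ with $E(0)=b^\circ$, and $E$ does not vanish for
$|y|\le8\eps$ if $\eps$ is small. The linearised system is triangular. Its
diagonal blocks are the identity (for $P$) and the map
\[
f\longmapsto\Big([y^{<0}]\big(E\cdot[y^{<0}](yf)\big),\ [y^{-1}]f\Big)
\]
from $\cB$ to $\cB\times\cs$. This map is invertible, because
$h\mapsto[y^{<0}](Eh)$ has inverse $h\mapsto[y^{<0}](h/E)$. The implicit
function theorem gives the first two claims.

Since $\Omega$ is small, $X$ has an inverse $z(x)$ on $|x|\ge3\eps$, with
values in $|z|>2\eps$. Hence $\cV$ is well defined, and $\cV=O(1/x)$ by the
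first equation of~\eqref{fixed}. Define $\cH$ by
\[
1-\cH(x,y)=\prod_{j=1}^d\frac{X(z)-X(z_j(y))}{z-z_j(y)},\qquad z=z(x).
\]
This function is holomorphic for $|x|,|y|\ge3\eps$, including infinity. It
vanishes if $x=\infty$, if $y=\infty$, or if $\tau=0$. Denoting by $P_d$
the leading coefficient of $P$, we have
\beq\label{Exy}
\big(y-\Phi(x)+\cV(x)\big)\big(1-\cH(x,y)\big)
=-P_d\prod_j\big(x-x_j(y)\big),
\eeq
which is a polynomial in $x$. Extracting $[x^{<0}y^0]$ gives
$\cV=[y^{-1}]\cH$, and extracting $[x^{<0}y^{<0}]$ gives~\eqref{eqA2}.

Now divide~\eqref{Exy} by $-P_dx^d$, take logarithms and expand in $1/x$.
The first factor only contributes polynomials in $y$, while $\log(1-\cH)$
only involves negative powers of $y$. Using Laurent expansions in
$3\eps<|y|<8\eps$, we get
\[
[x^{-k}]\log(1-\cH)=-\frac1k[y^{<0}]\sum_jx_j^k
=-\frac1k[y^{<0}](\cW+N)^k .
\]
The cases $k=1$ and $k=2$ give $[x^{-1}]\cH=\cW$ and
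$[x^{-2}]\cH=[y^{<0}](N\cW)$. In particular $[x^{-1}]\cV=\tau$. For
combinatorial parameters, the second equation of~\eqref{fixed} is now
exactly~\eqref{eqB2}, and the third one says that $H_{0,0}=w$. Cauchy's
estimates provide the bound required in Lemma~\ref{lem:unique}, and this
lemma concludes the proof.
\end{proof}

The Taylor coefficients in the theorem are polynomials in $b,g_3,\dots,g_m$.
Hence a polynomial or differential identity that holds for all
combinatorial parameters of $\cU$ is an identity of formal power series.

%==================================================================
\section{A reflection group}\label{sec:group}
%==================================================================

\subsection{Analytic continuation}
Let $\bx(y)=(x_1(y),\dots,x_d(y))$, and let $\sigma$ be the sum of the
roots of $\Phi$. By~\eqref{fixed}, the polynomials $P$ and $\Phi$ have the
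same two leading coefficients, so that $\sum_jz_j(y)=\sigma$.

\begin{Proposition}\label{prop:mono}
Let $\tau\ne0$. The vector $\bx$ can be continued along any path that
avoids $m$ distinct points $u_1,\dots,u_m$, and near $u_i$ it is a
holomorphic function of $\sqrt{y-u_i}$. The points $u_1,u_2$ are close to
$0$, and $u_3,\dots,u_m$ are the critical values of $P$. Loops in
$|y|>3\eps$ permute the $x_j$ as they permute the $z_j$. A simple loop
around one of $u_1,u_2$, drawn in $|y|<8\eps$, fixes $x_2,\dots,x_d$ and
acts by
\beq\label{affine}
x_1\longmapsto-x_1+(q-2)(x_2+\dots+x_d)+\ell(y)+(2-q)\sigma .
\eeq
\end{Proposition}
\begin{proof}
The statements on $|y|>3\eps$ are clear: $X$ is holomorphic for
$|z|>2\eps$, and $P$, like $\Phi^\circ$, has $d-1$ distinct critical
values. By~\eqref{fixed}, the function
\[
D=(2\cW-U)^2=U^2-4\cW(U-\cW)
\]
extends holomorphically to $|y|\le8\eps$. It is close to $y^2E(y)^2$, so it
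has exactly two zeroes $u_1,u_2$ in this disc, both close to $0$. If they
were equal, $\cW$ would be entire, hence zero, contradicting $\tau\ne0$.
By~\eqref{x1}, the two determinations of $x_1$ in the disc are
$N+(U\pm\sqrt D)/2$. Their sum is $\ell+(2-q)N$, and
$N=\sigma-x_2-\dots-x_d$.
\end{proof}

Write $y=\zeta^d$. By~\eqref{defV}, the components of $\bx$ near infinity
are the values, at the $d$ possible choices of $\zeta$, of the inverse
function of $x\mapsto(\Phi(x)-\cV(x))^{1/d}$. By Lagrange inversion, this
function is
\beq\label{xzeta}
x(\zeta)=\gamma\zeta+\frac\sigma d+\sum_{k\ge1}a_k\zeta^{-k},
\qquad a_k=-\frac1k[x^{-1}]\big(\Phi(x)-\cV(x)\big)^{k/d},
\eeq
where $\gamma=P_d^{-1/d}$. In particular $a_d=\tau/d$. For $1\le k<d$, the
coefficient $a_k$ is a non-zero multiple of $[x^{d-1-k}]\Phi$ plus a
function of the higher coefficients of $\Phi$.

\subsection{The group}
Let $e_1,\dots,e_d$ be the standard basis of $\cs^d$, and consider the
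symmetric bilinear form
\[
\la f,f'\ra=q\sum_jf_jf'_j+(2-q)\sum_jf_j\sum_jf'_j .
\]
Thus $\la e_i,e_i\ra=2$ and $\la e_i,e_j\ra=2-q$ for $i\ne j$. The
eigenvalues of this form are $q$ and
\[
\delta:=2d-(d-1)q.
\]
The linear part of~\eqref{affine} is the reflection
$r_0:f\mapsto f-\la f,e_1\ra e_1$. Let $\Gamma$ be the group generated by
$r_0$ and the transpositions $r_j$ of $e_j$ and $e_{j+1}$, for $1\le j<d$.
It preserves the form. The monodromy of $P$ is a transitive group generated
by transpositions, hence the whole symmetric group. Therefore every element
of $\Gamma$ is the linear part of some monodromy transformation of $\bx$.

\begin{Lemma}\label{lem:finite}
The group $\Gamma$ is finite if and only if $(q,m)$ is listed in
Theorem~\ref{thm:alg}. In these cases $q\delta\ne0$.
\end{Lemma}
\begin{proof}
Write $q=2+2\cos\vartheta$ and $[k]=\sin(k\vartheta)/\sin\vartheta$, which
is a polynomial in $q$. The product $r_0r_1$ sends $e_1$ to $(q-2)e_1+e_2$
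and $e_2$ to $-e_1$. Hence, for $k\in\zs$,
\beq\label{rotation}
(r_0r_1)^ke_1=[k+1]\,e_1+[k]\,e_2 .
\eeq
If $\Gamma$ is finite, then $[k]=0$ for some $k\ge1$, so that
$e^{i\vartheta}$ is a root of unity of order $n\ge3$. The matrices $r_j$
have entries in $\zs[q]$. After a Galois conjugation, we may thus assume
that $q=4\cos^2(\pi/n)$. Then the vectors $e_1/\sqrt2$ and
$(e_{j+1}-e_j)/\sqrt{2q}$ form a basis of unit vectors. The products of
consecutive ones are $-\cos(\pi/n),-\frac12,\dots,-\frac12$, and the other
products vanish. So $\Gamma$ is the Coxeter group whose diagram is a path
with $d$ vertices and labels $n,3,\dots,3$. The finite groups of this form
are $I_2(n)$, $A_d$, $B_d$, $H_3$ and $H_4$, and their form is positive
definite~\cite[Chap.~2 and Sec.~6.4]{humphreys}.
\end{proof}

\subsection{Sections}
In this subsection and in Sections~\ref{sec:quad} and~\ref{sec:gen}, we
assume that $q\delta\ne0$. The vector $\bv$ with components
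\[
v_j(y)=x_j(y)-\big(\ell(y)+(2-q)\sigma\big)/\delta
\]
then has linear monodromy: \eqref{affine} becomes $\bv\mapsto r_0\bv$. Its
expansion at infinity is
\beq\label{vzeta}
v(\zeta)=-\lambda\zeta^d+\gamma\zeta+\sum_{k\ge0}a_k\zeta^{-k},
\eeq
where $\lambda=\ell_1/\delta$ and
$a_0=\sigma/d-(\ell_0+(2-q)\sigma)/\delta$. By the observations
following~\eqref{xzeta}, the numbers
\beq\label{coords}
\lambda,\ \gamma,\ \sigma,\ a_0,\dots,a_d
\eeq
are coordinates on $\cU$, of which $\Phi$, $\ell$ and $\tau$ are rational
functions. We work in an arbitrary small ball $\cU'\subset\cU$ on which
$\tau\ne0$. There, the $u_i$ are holomorphic functions of the parameter,
and the monodromy is constant.

\begin{Definition}
A \emph{section} is a multivalued holomorphic function from
$\cs\setminus\{u_1,\dots,u_m\}$ to $\cs^d$ that transforms by the same
matrices as $\bv$ along all loops. It is \emph{tame} if it is
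$O(|y-u_i|^{-1/2})$ at each $u_i$ and bounded at infinity.
\end{Definition}

The monodromy at infinity permutes the components cyclically. Hence, like
$\bv$, a tame section $\phi$ is described there by a single series, which
we write $\sum_{k\ge0}\phi^{[k]}\zeta^{-k}$. Near each $u_i$ we fix a
determination. The local monodromy is the reflection in a vector $n_i$ with
$\la n_i,n_i\ra=1$. A section that is $O(|y-u_i|^{-1/2})$ therefore has the
form
\[
\phi(y)=\frac{\psi_i(\phi)+O(y-u_i)}{\sqrt{y-u_i}}\;n_i
+(\text{a holomorphic function orthogonal to }n_i),
\]
and this defines the number $\psi_i(\phi)$.

If $\partial$ is a derivation with respect to the parameter, taken at fixed
$y$, then $\partial\bv$ is a section. So is $\partial_y\bv$. Since $\bv$ is
holomorphic in the parameter and in $\sqrt{y-u_i}$, both are
$O(|y-u_i|^{-1/2})$, and
\beq\label{rauch}
\psi_i(\partial\bv)=-(\partial u_i)\,\psi_i(\partial_y\bv).
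\eeq

For tame sections $\phi$ and $\phi'$, the function $\la\phi,\phi'\ra$ is
single valued. It is thus rational in $y$, with at most a simple pole at
$u_i$, of residue $\psi_i(\phi)\psi_i(\phi')$. Summing over the $d$ choices
of $\zeta$ gives its expansion at infinity:
\beq\label{pairing}
\la\phi,\phi'\ra=\sum_{k+l\equiv0\bmod d}
\eta_k\,\phi^{[k]}\phi'^{[l]}\,\zeta^{-k-l},
\qquad
\eta_k=\begin{cases}d\delta&\text{if }d\text{ divides }k,\\
dq&\text{otherwise.}\end{cases}
\eeq
The residue theorem now yields
\beq\label{residue}
\sum_{i=1}^m\psi_i(\phi)\psi_i(\phi')
=\sum_{\alpha=0}^d\eta_\alpha\,\phi^{[\alpha]}\phi'^{[d-\alpha]} .
\eeq
By~\eqref{vzeta}, the sections
\[
\phi_\alpha:=\partial\bv/\partial a_\alpha=\zeta^{-\alpha}+O(\zeta^{-d-1}),
\qquad0\le\alpha\le d,
\]
are tame. Let $\Psi$ be the $m\times m$ matrix with entries
$\Psi_{i\alpha}=\psi_i(\phi_\alpha)$.

\begin{Lemma}\label{lem:rigid}
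The matrix $\Psi^{\mathrm t}\Psi$ is antidiagonal, with entries
$\eta_0,\dots,\eta_d$. For a tame section $\phi$, the following are
equivalent:
\[
\text{\rm(a) }\phi=0;\qquad
\text{\rm(b) }\psi_i(\phi)=0\text{ for all }i;\qquad
\text{\rm(c) }\phi=O(\zeta^{-d-1}).
\]
Moreover, $\psi_i(\partial_y\bv)\ne0$ for all $i$.
\end{Lemma}
\begin{proof}
The first claim is~\eqref{residue}, and it shows that $\Psi$ is invertible.
Taking $\phi'=\phi_\alpha$ in~\eqref{residue} then shows that (b) and (c)
are equivalent. When they hold, $\la\phi,\phi_\alpha\ra$ is entire and
vanishes at infinity, so it is zero. For large $y$, the vectors
$\phi_0(y),\dots,\phi_{d-1}(y)$ form a basis of $\cs^d$, because their
leading terms form a Vandermonde matrix. As the form is non-degenerate,
$\phi=0$. Finally, if $\psi_i(\partial_y\bv)$ were zero, a row of $\Psi$
would vanish by~\eqref{rauch}.
\end{proof}

%==================================================================
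\section{Solution for coloured quadrangulations}\label{sec:quad}
%==================================================================

We prove here the expression of $\Qgf$ and Property~(1) in
Theorem~\ref{thm:quad}.

\begin{Lemma}\label{lem:formal}
With the initial conditions of Theorem~\ref{thm:quad}, the
system~\eqref{system} has a unique solution for every $q$. Its coefficients
are polynomials in $q$, and it satisfies Property~(1).
\end{Lemma}
\begin{proof}
Denote the coefficients by $R_n,S_n,T_n$. The terms of order $0$, and those
of order $1$ in the last two equations, say that $S_1=1$, $T_1=0$ and
$T_2=1/2$. For $n\ge2$, extract the coefficient of $t^{n-1}$ in the first
equation and that of $t^n$ in the other two. This expresses
\[
n(R_n+S_n),\qquad 3(n-1)R_n+(n+1)T_{n+1},\qquad3(n-1)S_n+(n+1)T_{n+1}
\]
as polynomials in $q$ and in the $R_k,S_k,T_{k+1}$ with $k<n$. These three
linear forms are independent, which proves the first two claims. Finally,
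the triple $(-\Sgf(-t),-\Rgf(-t),\Tgf(-t))$ solves the system in which $p$
and $q$ are exchanged.
\end{proof}

By polynomiality, it suffices to prove the expression of $\Qgf$ when
$pq\neq0$. We take $d=3$, so that $\delta=2p$, and $b^\circ=-q$. We
consider the parameters
\[
\Phi(x)=x^3+sx,\qquad\ell=0,\qquad\tau=-qt,
\]
with $(s,t)$ close to $(1,0)$. For $s=1$ they correspond to $\nu=1-q$,
$g_4=1/q$ and $w=t$. The map $(P(z),\cW(y))\mapsto(-P(-z),-\cW(-y))$
preserves~\eqref{fixed}, so $P$ and $\cW$ are odd by uniqueness. Hence the
series $v(\zeta)=x(\zeta)$ is odd, $u_2=-u_1$ and $u_4=-u_3$.
By~\eqref{xzeta},
\[
v(\zeta)=\zeta-\frac s3\,\zeta^{-1}-\frac{qt}3\,\zeta^{-3}
+a_5\zeta^{-5}+O(\zeta^{-7}).
\]
When $s=1$, Theorem~\ref{thm:sol} and~\eqref{PQ} give
$\cV=-qt/x+q(q-1)t^2(1+\Qgf)/x^3+\cdots$. Inserting this in~\eqref{xzeta},
we find
\beq\label{a5}
a_5=\frac1{81}-\frac29\,qt+\frac13\,q(q-1)t^2(1+\Qgf).
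\eeq
Define
\[
Y_1=0,\qquad Y_2=u_1^2,\qquad Y_3=u_3^2,\qquad h_k=a_5+Y_k/6 .
\]
These are holomorphic functions of $(s,t)$, including at $t=0$, since
$Y_2=-u_1u_2$ is symmetric in the zeroes of $D$. At $(s,t)=(1,0)$ we have
$Y_2=0$ and $Y_3=-4/27$.

\begin{Proposition}\label{prop:orth}
For $k\ne l$,
\beq\label{orth}
3\,\partial_th_k\,\partial_th_l+2pq\,\partial_s(h_k+h_l)=0 .
\eeq
Moreover, $s\,\partial_sh_k=3h_k-2t\,\partial_th_k$.
\end{Proposition}
\begin{proof}
By continuity we may assume $t\ne0$. The section
$(2s\partial_s+4t\partial_t+3y\partial_y-1)\bv$ is tame and
$O(\zeta^{-5})$, so it vanishes by Lemma~\ref{lem:rigid}. Its coefficient
of $\zeta^{-5}$ and the identity~\eqref{rauch} give
\beq\label{homog}
(2s\partial_s+4t\partial_t)\,a_5=6a_5,\qquad
(2s\partial_s+4t\partial_t)\,u_i=3u_i .
\eeq
This proves the second claim.

Let $Y=y^2=\zeta^6$, and let $L$ be the space spanned by the three sections
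\begin{align*}
\partial_Y\bv&=\tfrac16\zeta^{-5}+O(\zeta^{-7}),\\
\partial_t\bv&=-\tfrac q3\zeta^{-3}+(\partial_ta_5)\zeta^{-5}+O(\zeta^{-7}),\\
\partial_s\bv&=-\tfrac13\zeta^{-1}+(\partial_sa_5)\zeta^{-5}+O(\zeta^{-7}).
\end{align*}
The first one, $\partial_y\bv/(2y)$, is allowed a pole at $y=0$. The
coefficients $\phi^{[1]},\phi^{[3]},\phi^{[5]}$ are linear coordinates on
$L$. For $\phi,\phi'\in L$, the rational function $\la\phi,\phi'\ra$ is
even in $y$, hence rational in $Y$. By~\eqref{pairing}, its coefficient of
$1/Y$ at infinity is
\[
G(\phi,\phi')=3q\big(\phi^{[1]}\phi'^{[5]}+\phi^{[5]}\phi'^{[1]}\big)
+6p\,\phi^{[3]}\phi'^{[3]} ,
\]
a non-degenerate bilinear form on $L$.

Let $\xi_k$ be the linear form on $L$ taking the values $1$,
$-\partial_tY_k$ and $-\partial_sY_k$ on our three sections. We claim that
$\la\phi,\phi'\ra$ has at most simple poles, located at $Y_1,Y_2,Y_3$, with
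residues $c_k\,\xi_k(\phi)\xi_k(\phi')$ for some constants $c_k$. For
$k=2,3$ this follows from~\eqref{rauch}. For $k=1$, note that
$\la\partial_y\bv,\partial_t\bv\ra$ and $\la\partial_y\bv,\partial_s\bv\ra$
are odd and regular at $y=0$. Thus the only product that can have a pole at
$Y=0$ is
$\la\partial_Y\bv,\partial_Y\bv\ra=\la\partial_y\bv,\partial_y\bv\ra/(4Y)$,
and the claim follows. The residue theorem gives
\beq\label{G}
G=\sum_{k=1}^3c_k\,\xi_k\otimes\xi_k .
\eeq
Since $G$ has rank $3$, the $\xi_k$ form an orthogonal basis for the dual
form $G^*$, and $G^*(\xi_k,\xi_k)=1/c_k$. In coordinates,
\[
\tfrac16\,\xi_k(\phi)=\phi^{[5]}+\tfrac3q\,(\partial_th_k)\,\phi^{[3]}
+3\,(\partial_sh_k)\,\phi^{[1]} .
\]
Hence the orthogonality of $\xi_k$ and $\xi_l$ reads
\[
\frac{3\,\partial_sh_k+3\,\partial_sh_l}{3q}
+\frac9{q^2}\,\frac{\partial_th_k\,\partial_th_l}{6p}=0,
\]
which is~\eqref{orth}.
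\end{proof}

Now set $s=1$, and define $\Rgf,\Sgf,\Tgf$ by
\[
h_1=\frac1{81}-\frac29\,q\Rgf,\qquad
h_2=\frac1{81}+\frac29\,p\Sgf,\qquad
h_3=-\frac1{81}-\frac23\,pq\Tgf .
\]
These series have constant term $0$, and
$\Rgf=t-\frac32(q-1)t^2(1+\Qgf)$ by~\eqref{a5}.
Proposition~\ref{prop:orth} gives $3h_k'h_l'+2pq\Lambda(h_k+h_l)=0$. The
cases $(k,l)=(1,2)$, $(1,3)$ and $(2,3)$ are the three equations
of~\eqref{system}. Together with Lemma~\ref{lem:formal}, this proves the
expression of~$\Qgf$.

%==================================================================
\section{Solution for general degrees}\label{sec:gen}
%==================================================================

We return to arbitrary $d$ and arbitrary parameters in $\cU'$. In the
coordinates~\eqref{coords}, define
\[
\cE_1=\lambda\partial_\lambda+\gamma\partial_\gamma
+\sum_{\alpha=0}^da_\alpha\partial_{a_\alpha},\qquad
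\cE_2=\lambda\partial_\lambda+\frac\gamma d\,\partial_\gamma
-\sum_{\alpha=0}^d\frac\alpha d\,a_\alpha\partial_{a_\alpha}.
\]

\begin{Theorem}\label{thm:system}
Let $J=-\frac1d\,\Psi\diag(0,1,\dots,d)\,\Psi^{-1}$. Then
\beq\label{du}
\frac{\partial u_i}{\partial a_\alpha}
=\frac{\Psi_{i\alpha}}{\lambda\Psi_{i,0}-\gamma\Psi_{i,d-1}/d},\qquad
\partial_\sigma u_i=\cE_1u_i=0,\qquad\cE_2u_i=-u_i,
\eeq
and for every derivation $\partial$ with respect to the parameter,
\beq\label{dPsi}
\partial\Psi_{j\alpha}=\sum_{i\ne j}J_{ji}\,\Psi_{i\alpha}\,
\frac{\partial u_j-\partial u_i}{u_j-u_i}.
\eeq
Moreover, each coefficient $a_k$ with $k\ge1$ is a rational function of
$\lambda$, $\gamma$, the $u_i$ and the entries of $\Psi$.
\end{Theorem}
\begin{proof}
By~\eqref{vzeta} and Lemma~\ref{lem:rigid}(c), we have
\beq\label{dyv}
\partial_y\bv=-\lambda\phi_0+\frac\gamma d\,\phi_{d-1},\qquad
\partial_\sigma\bv=0,\qquad\cE_1\bv=\bv,\qquad\cE_2\bv=y\,\partial_y\bv .
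\eeq
Applying $\psi_i$ and using~\eqref{rauch} gives~\eqref{du}.

Let $\theta_i=\sum_\alpha(\Psi^{-1})_{\alpha i}\,\phi_\alpha$. Then
$\psi_j(\theta_i)$ is $1$ if $j=i$ and $0$ otherwise. In particular
$\theta_i$ is bounded near $u_j$ for $j\ne i$, and so
$(y-u_i)\partial_y\theta_i$ is tame. Since
$\partial_y\theta_i=O(\zeta^{-d-1})$, the coefficient of $\zeta^{-\alpha}$
in this section is $-\frac\alpha d(\Psi^{-1})_{\alpha i}$ for
$\alpha\le d$. By Lemma~\ref{lem:rigid},
\beq\label{fuchs}
(y-u_i)\,\partial_y\theta_i=\sum_jJ_{ji}\,\theta_j .
\eeq
In particular, $J_{ii}=-1/2$, and
$\psi_j(\partial_y\theta_i)=J_{ji}/(u_j-u_i)$ for $j\ne i$.

Next, consider the section
$\partial\phi_\alpha+\sum_i\Psi_{i\alpha}(\partial u_i)\,\partial_y\theta_i$.
Its terms in $(y-u_i)^{-3/2}$ cancel, and it is $O(\zeta^{-d-1})$. Hence it
is tame, and it vanishes. As $\phi_\alpha=\sum_i\Psi_{i\alpha}\theta_i$, we
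obtain
\[
\big(\partial+(\partial u_j)\,\partial_y\big)\phi_\alpha
=\sum_{i\ne j}\Psi_{i\alpha}\,(\partial u_j-\partial u_i)\,
\partial_y\theta_i .
\]
The operator on the left annihilates $y-u_j$. Applying $\psi_j$ therefore
gives~\eqref{dPsi}.

Finally, for $k>d$, the coefficient of $\zeta^{-k}$ in~\eqref{fuchs} gives
\[
\frac kd\,\theta_i^{[k]}+\sum_jJ_{ji}\,\theta_j^{[k]}
=\frac{k-d}d\,u_i\,\theta_i^{[k-d]} .
\]
Since $-k/d$ is not an eigenvalue of $J$, an induction shows that all
$\theta_i^{[k]}$ are rational in $u=(u_1,\dots,u_m)$ and $\Psi$. The last
claim now follows from the first identity of~\eqref{dyv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DA}]
Take $q$ transcendental. Let $\mathbb F$ be the field of meromorphic
functions on $\cU'$ generated over $\cs$ by $\lambda,\gamma,\sigma,a_0$,
the $u_i$ and the entries of $\Psi$. By Theorem~\ref{thm:system}, it
contains all the $a_k$, hence the parameters and all coefficients of $\cV$.
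By~\eqref{du} and~\eqref{dPsi}, it is stable under all partial derivatives.

The matrices $\Psi$ with a given invertible value of $\Psi^{\mathrm t}\Psi$
form a variety of dimension $\binom m2$. Hence $\mathbb F$ has
transcendence degree at most $4+m+\binom m2$ over $\cs$. Over the field of
the $m+3$ parameters, its transcendence degree is thus at most
$n:=\binom m2+1$.

Define $b$ and the $g_k$ on all of $\cU$ by the same formulas as for
combinatorial parameters. Let $\Mgf=\frac1b\sum_kg_k[x^{-k-1}]\cV$, and let
$\partial=\sum_kg_k\partial_{g_k}$, taken at fixed $\ell$ and $\tau$. The
functions $\Mgf,\partial\Mgf,\dots,\partial^n\Mgf$ belong to $\mathbb F$,
so they satisfy a non-trivial polynomial relation whose coefficients are
polynomials in the parameters. By analytic continuation it holds on $\cU$.

We specialise this relation to $\ell_0=0$ (Section~\ref{sec:fps}), and
obtain an identity of formal series. These series have coefficients in
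$\qs[q]$. Expanding the relation on a basis of $\cs$ over $\qs(q)$, we may
therefore take its coefficients in $\qs[q,\nu,w,g_1,\dots,g_m]$. Replacing
$g_k$ by $tg_k$ turns $\partial$ into $t\,d/dt$ and gives the differential
equation. The last statement follows from the specialisation principle.
\end{proof}

%==================================================================
\section{Nature of the series and asymptotics}\label{sec:nature}
%==================================================================

\subsection{Algebraic cases}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemma~\ref{lem:finite}, we must show that $\Pgf$ is algebraic if and
only if $\Gamma$ is finite.

Assume that $\Pgf$ is algebraic. For a generic combinatorial parameter,
$\cV(x)$ is an algebraic function and $a_1\cdots a_d\ne0$. The first fact
implies that $\bx(y)$ has finitely many determinations. The second one
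implies, by~\eqref{xzeta}, that no non-trivial linear combination of the
$x_j(y)$ is a polynomial in $y$. Hence monodromy transformations with
distinct linear parts give distinct determinations, and $\Gamma$ is finite.
This argument does not require $q\delta\ne0$.

Conversely, assume that $\Gamma$ is finite. Then $q$ is algebraic and
$q\delta\ne0$. We use the following standard
fact~\cite[Sec.~6.3]{serre}: if $K\subset\cs$ is an algebraically closed
field, a finite Galois cover of the sphere whose branch points lie in
$K\cup\{\infty\}$ is defined over $K$, together with its automorphisms.

Fix a point of $\cU'$, and let $K$ be the algebraic closure in $\cs$ of
$\qs(\lambda,\gamma,\sigma,u_1,\dots,u_m)$. Its transcendence degree is at
most $d+4$. Consider the Galois cover with group $\Gamma$ defined by the
monodromy of $\bv$. Then $\bv$ is a $\Gamma$-equivariant $d$-tuple of
rational functions on this cover, with poles only above infinity, and with
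polar part $-\lambda\zeta^d+\gamma\zeta$. It is the only such tuple: the
difference of two of them is a tame section satisfying
Lemma~\ref{lem:rigid}(b). These conditions form a linear system defined
over $K$, so $\bv$ is defined over $K$.

It follows that all $a_k$, and hence all parameters, belong to $K$, and
that the function $\cV$ is algebraic over $K(x)$. Thus, for each point of
$\cU'$ and each large complex number $x$, the $d+6$ numbers formed by the
parameters, $x$ and $\cV(x)$ are algebraically dependent over $\qs$. There
are countably many polynomials with rational coefficients. By Baire's
theorem, one non-zero polynomial works on an open set, hence everywhere. It
must involve $\cV(x)$. Specialising to $\ell_0=0$ shows that $\Pgf$ is
algebraic. The statement on $\Mgf$ follows from Section~\ref{sec:fps}.
\end{proof}

\subsection{The series of coloured quadrangulations}
Let
\[
\Agf=\Rgf'+6pt,\qquad\Bgf=\Sgf'-6qt,\qquad\Cgf=\Tgf'+2t .
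\]
The system~\eqref{system} can be written
\beq\label{products}
\begin{aligned}
\Agf\Bgf&=1+9p\Sgf-9q\Rgf-36pqt^2,\\
\Agf\Cgf&=3\Rgf+9p\Tgf+12pt^2,\\
\Bgf\Cgf&=3\Sgf-9q\Tgf-12qt^2 .
\end{aligned}
\eeq
Differentiating, we obtain
\beq\label{ABC}
\begin{aligned}
(\Agf\Bgf)'&=9(p\Bgf-q\Agf+4pqt),\\
(\Agf\Cgf)'&=3(\Agf+3p\Cgf-4pt),\\
(\Bgf\Cgf)'&=3(\Bgf-3q\Cgf+4qt).
\end{aligned}
\eeq
Set $\Pi=\Bgf\Cgf$ and $\Sigma=\Bgf-3q\Cgf$. We eliminate $\Sgf,\Tgf$
from~\eqref{products}, and $\Bgf',\Cgf'$ from~\eqref{ABC}. This gives
\[
3p\,\Pi-\Agf\,\Sigma=18q\Rgf+36pqt^2-1,\qquad
(9p-\Agf')\,\Pi-6pt\,\Sigma=6qt\Agf .
\]
The determinant $\Agf(9p-\Agf')-18p^2t$ of this linear system has constant
term $6$. Hence $\Pi$ and $\Sigma$ are rational in $t,\Rgf,\Rgf',\Rgf''$.
The equation $\Pi'=3(\Sigma+4qt)$ is then a differential equation of order
$3$ for $\Rgf$, which proves Property~(2).

We also see that if $\Rgf$ is algebraic, then so are $\Bgf$ and $\Cgf$.
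When $p\ne0$, it follows from~\eqref{products} that $\Sgf$ and $\Tgf$ are
algebraic too.

\begin{Lemma}\label{lem:braid}
If $pq\ne0$ and $\Rgf$ is algebraic, then $q=2+2\cos\vartheta$ with
$\vartheta/\pi\in\qs\setminus\zs$.
\end{Lemma}
\begin{proof}
We use the parameters of Section~\ref{sec:quad}, with $s=1$. Let us first
show that $u$ and $J$ are algebraic functions of $t$. The $h_k$ are
algebraic, hence so are the $u_i$ and, by~\eqref{homog}, their derivatives
in $s$ and $t$. The constants $c_k$ of~\eqref{G} are algebraic as well.
They determine the residues $\psi_i(\partial_y\bv)^2$ of
$\la\partial_y\bv,\partial_y\bv\ra$. By Lemma~\ref{lem:rigid},
\[
\phi_1=-3\,\partial_s\bv,\qquad\phi_2=3\,\partial_y\bv,\qquad
\phi_3=-\tfrac3q\,\partial_t\bv .
\]
So~\eqref{rauch} shows that three columns of $\Psi$ are algebraic. The
remaining column, of index $0$, is determined by them and by the value of
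$\Psi^{\mathrm t}\Psi$. Thus $J$ is algebraic.

We now regard~\eqref{fuchs} as a scalar linear system of rank $4$. The
three components of $(\theta_i)_i$ are independent solutions, on which the
monodromy acts as on $\bv$. The action on the one-dimensional quotient is
trivial, because $J_{ii}=-1/2$ makes the determinant of each local
monodromy equal to $-1$. Hence the trace of the monodromy along a loop is
$1$ plus the trace of the corresponding element of $\Gamma$.

Rescale $y$ so that the singular points are $-1,-c,c,1$, where $c=u_1/u_3$.
This does not change $J$. The function $c^2$ is holomorphic, non-constant
and vanishes at $t=0$, so we can start from a small value of $t$ with
$0<c<1$. Take the standard loops around $-1,-c,c,1$, based in the upper
half-plane. The polynomial $P$ is an odd cubic, so its branch $z_1$ meets
one of the other two branches at $1$, and the remaining one at $-1$. The
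four monodromies of $\bv$ are therefore
\[
r',\ r_0,\ r_0,\ r_1,
\]
where $r'$ is the transposition of $e_1$ and $e_3$.

The functions $c$ and $J$ live on a compact Riemann surface. Move $t$ along
a path of this surface that avoids the poles of $J$ and the points where
$c\in\{0,\pm1,\infty\}$, dragging the loops along. The trace of the
monodromy along each loop is holomorphic and initially constant, so it
stays constant. Let $c$ run along the real axis to a point near $1$, turn
once around $1$ and come back; we perturb this circuit to avoid finitely
many bad values. Since $c$ has finite degree, some power of the circuit,
say the $k_0$-th, lifts to a closed path.

Performing the circuit $k$ times, in the appropriate direction, conjugates
the first two monodromies by $(r'r_0)^k$ and the last two by $(r_0r_1)^k$.
By~\eqref{rotation}, the two middle ones become the reflections in
\[
f=-[k-1]\,e_1-[k]\,e_3\qquad\text{and}\qquad f'=[k+1]\,e_1+[k]\,e_2 .
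\]
The trace of their product is $\la f,f'\ra^2-1$. Using
$[k+1][k-1]=[k]^2-1$ and $[k+1]+[k-1]=(q-2)[k]$, we find
\[
\la f,f'\ra=2-pq\,[k]^2 .
\]
The trace takes the same value for all multiples $k$ of $k_0$. Hence $[k]$
takes finitely many values on these multiples. This forces
$\vartheta/\pi\in\qs\setminus\zs$.
\end{proof}

\begin{proof}[Proof of Property~{\rm(3)}]
For $q=2$ and $q=(3\pm\sqrt5)/2$, the series $\Qgf$ is algebraic by
Theorem~\ref{thm:alg} and~\eqref{PQ}. For $q=3$ it is not even
D-finite~\cite[Thm.~1.1]{BMEP}.

Assume that $q\ne3$ and that $\Rgf$ is algebraic. Then so is $\Sgf$, and by
Property~(1), so is the series $\Rgf$ associated with $3-q$. This excludes
$q=0$. Lemma~\ref{lem:braid} now applies to both $q$ and $3-q$, and shows
that all Galois conjugates of these two numbers are positive. If
$e^{i\vartheta}$ has order $n\ge3$, one conjugate of $q$ is
$2+2\cos(2\pi/n)$. It must be less than $3$, so $n\in\{3,4,5\}$. That is,
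$q\in\{1,2,(3\pm\sqrt5)/2\}$.
\end{proof}

\subsection{Asymptotics}
Let $q\ge4$ be an integer, so that $p<0$. The series $1-\Agf$ has
non-negative coefficients and a positive linear term. The same holds for
$1-\Bgf$. Indeed, by Property~(1),
\[
\Sgf=t+\frac32(p-1)t^2
\Big(1+\sum_Q\frac{\chi_Q(p)}{p(p-1)}(-t)^{\ff(Q)}\Big),
\]
and $\chi_Q(p)$ has sign $(-1)^{\vv(Q)}=(-1)^{\ff(Q)}$ when $p<0$. Let
$\rho\in(0,\infty)$ be the supremum of the $t>0$ at which $\Agf$ and $\Bgf$
converge and are positive.

\begin{Proposition}\label{prop:sing}
Near $\rho$, the series $\Rgf'$ is a holomorphic function of
$\sqrt{1-t/\rho}$ with a non-zero linear term. It has no other singularity
in $|t|\le\rho$.
\end{Proposition}
\begin{proof}
Solving~\eqref{ABC} for $\Cgf'$ gives
\beq\label{Cprime}
\Cgf'=3+6t\,\frac{q\Agf-p\Bgf-3pq\Cgf}{\Agf\Bgf}.
\eeq
This equation is linear in $\Cgf$, so $\Cgf$ is analytic, positive and
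increasing on $(0,\rho)$. By~\eqref{ABC}, the positive functions
$\Agf\Cgf$ and $\Bgf\Cgf$ have derivatives that are bounded above. They
therefore have finite limits at $\rho$.

Suppose that $\Agf$ and $\Bgf$ both have positive limits at $\rho$. Then so
has $\Cgf$, and the system~\eqref{ABC}, which is regular where
$\Agf\Bgf\Cgf\ne0$, continues the three functions through $\rho$. By
Pringsheim's theorem, this contradicts the definition of $\rho$. Hence
$\Agf\Bgf\to0$. Since $(\Agf\Bgf)'$ is bounded, \eqref{Cprime} shows that
$\Cgf'/\Cgf$ is not integrable at $\rho$. Thus $\Cgf\to\infty$, and both
$\Agf$ and $\Bgf$ are $O(1/\Cgf)$.

Write $z=1/\Cgf$. Then~\eqref{ABC} and~\eqref{Cprime} give
\[
\Agf\Bgf=-36pq\rho\,(\rho-t)\big(1+O(z+\rho-t)\big),\qquad
\frac{\Cgf'}{\Cgf}=\frac{1+O(z+\rho-t)}{2(\rho-t)} .
\]
The second estimate implies first that $z=O((\rho-t)^{1/3})$, and then that
$(\rho-t)\Cgf^2$ has a finite positive limit. By the first estimate, the
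limits of $F_1=\Agf\Cgf$ and $F_2=\Bgf\Cgf$ are positive. Taking $z$ as the
variable, we have
\[
\frac{dt}{dz}=z\Theta,\qquad
\frac{dF_1}{dz}=3(F_1z^2+3p-4ptz)\Theta,\qquad
\frac{dF_2}{dz}=3(F_2z^2-3q+4qtz)\Theta,
\]
where
\[
\Theta=\frac{F_1F_2}{18pqt-6t(qF_1-pF_2)z^2-3F_1F_2z^3}.
\]
This system is regular at $z=0$, where $\Theta<0$. Hence $t$ and
$\Agf=zF_1$ are holomorphic in $z$, and $\rho-t$ has a double zero at
$z=0$. This proves the first claim. In particular, $\Qgf$ has radius $\rho$
and $\Qgf(\rho)$ is finite.

For the second claim, let $K=1+\Qgf$. A quadrangulation is obtained
uniquely from one without multiple edges by replacing each edge with a
possibly trivial quadrangulation of a digon. This is the block
decomposition of~\cite{tutte-census}, read on quadrangulations. The weight
$\chi_Q(q)/(q(q-1))$ is multiplicative under this substitution. Hence
$K=B(tK^2)$ for a series $B$ with non-negative coefficients.
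Differentiating shows that $2tKB'(tK^2)<1$ on $(0,\rho)$. If $|t|=\rho$ and
$t\ne\rho$, then $|K(t)|<K(\rho)$. So $B$ is analytic at $tK^2$, and
$|2tKB'(tK^2)|<1$. By the implicit function theorem, $K$ is analytic
at~$t$.
\end{proof}

By singularity analysis~\cite[Chap.~VI]{FS}, the coefficient
$[t^n]\Rgf'$ is asymptotic to a non-zero constant times
$\rho^{-n}n^{-3/2}$. This gives Property~(4), with $\mu=1/\rho$, and
completes the proof of Theorem~\ref{thm:quad}. The behaviour
$\mu^n/(n\log n)^2$ found in~\cite{BMEP} is thus specific to three colours
among integers $q\ge2$.

%==================================================================
\section{Final comments and perspectives}\label{sec:final}
%==================================================================

\subsection{Bijections}
Our proof of the reciprocity between $q$ and $3-q$ is analytic. The first
equation of~\eqref{system} only involves the chromatic polynomials of
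quadrangulations, evaluated at these two points. A combinatorial proof of
it would be very welcome, as would an interpretation of $\Tgf$. One may
also ask whether the reciprocity extends to all values of~$\nu$.

\subsection{Transcendence}
The converse in Theorem~\ref{thm:alg} concerns the series $\Pgf$. For
$\Mgf$ itself, our only converse is the one that follows from
Property~(3). It leaves open the case $m=3$, and the case
$q=(3\pm\sqrt5)/2$ with $m\ge6$. Equation~\eqref{orth} has the form of the
relation between the canonical coordinates of a three-dimensional Frobenius
manifold, and such manifolds are governed by the sixth Painlev\'e
equation~\cite{dubrovin}. We therefore expect that, for $q\ne1$, the series
$\Qgf$ is D-finite only when it is algebraic. We have not proved this.

\subsection{Phase transitions}
We have derived asymptotic results only for proper colourings of
quadrangulations. For general degrees, the Potts transition should occur
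when $u_1$ or $u_2$ meets a critical value of $P$. The two reflections
involved generate a dihedral group that depends on $q$ but not on $m$. This
suggests a route, through Theorem~\ref{thm:system}, to proving that the
critical exponents do not depend on the degrees.

\end{document}
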